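\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\zz}{\mathbf{Z}}
\newcommand{\qq}{\mathbf{Q}}
\newcommand{\ff}{\mathbf{F}}
\newcommand{\pp}{\mathbf{P}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}

\begin{center}
{\Large\bf Cohomological dimension of henselian $C_r$ fields}\\
\vskip 4mm
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 4mm
\tableofcontents

\subsection{Introduction}
This paper is about the Galois cohomology of a henselian valued field
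$K$ at the characteristic $p$ of its residue field. We make no
assumption on the value group, the residue field or the defect. Recall
that a field is $C_r$ if every form of degree $d$ in more than $d^r$
variables over it has a nontrivial zero. Serre \cite[II.4.5]{Serre}
asked whether such a field has cohomological dimension at most $r$. We
prove that the answer is positive for $K$ at the prime $p$. More
generally, we prove for $K$ one of the two implications conjectured by
Kato and Kuzumaki \cite{KK} (Theorem \ref{main}):
$$K\ \mbox{is}\ C_i^q\quad\Longrightarrow\quad \cd_p(K)\le i+q.$$
It follows that Serre's question has a positive answer, at all primes,
for every henselian field whose residue field has cohomological
dimension at most $3$. For $p$ odd and $K$ of characteristic zero we
also attach to $K$ an elementary invariant $\rho(K)$, its approximate
$p$-rank, and show that
$$\rho(K)\le \cd_p(K)\le \rho(K)+1$$
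(Theorem \ref{rank}). We deduce that a central simple $K$-algebra of
period $p^s$ has index dividing $p^{s\cd_p(K)}$, with a similar bound
for cohomology classes of higher degree (Corollary \ref{index}).

For arbitrary fields, Serre's question has a positive answer at the
prime $2$ by the Milnor conjecture, and for $r\le 2$ by the work of
Merkurjev and Suslin. Krashen and Matzri \cite{KM} answered it for
$p=3$, $r\le 4$. For $p\ge 5$ and $r\ge 3$ they obtained the bound
$\cd_p\le\lceil (r-2)\log_2p+1\rceil$. For valued fields of mixed
characteristic, with value group $\Gamma$ and residue field $\kappa$,
the known approach to $\cd_p$ is the formula
$$\cd_p(K)=\dim_{\ff_p}(\Gamma/p\Gamma)+\dim_p(\kappa),$$
where $\dim_p$ is Kato's $p$-dimension. It is due to Kato \cite{Kato}
for complete discretely valued fields, and to Izquierdo, Lucchini
Arteche and Manzano Flores \cite{ILM} for maximally complete fields of
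finite rank. For these fields it reduces Serre's question to its analog
in characteristic $p$, for which see Arason and Baeza \cite{AB}. As
observed in \cite{ILM}, the formula is false for general henselian
fields, and the graded pieces of the unit filtration need not detect
all classes. Our bound on the index extends to all henselian fields a
theorem of Srimathy for complete discretely valued fields, which
improved earlier bounds of Parimala and Suresh \cite{PS}. See
\cite{Dutta} for an account of that theorem and a refinement of it.

We use the unit filtration on Milnor K-theory from \cite{Kato} and
\cite{BK}, but we do not compute its graded pieces. We show instead
that a point of a certain Fermat hypersurface moves a symbol down the
filtration by an amount which depends only on $p$ and on the length of
the symbol. Finitely many such steps kill the symbol. The hypersurfaces
are lifts of the ones which appear in the theory of $p$-bases, and
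Section \ref{sec3} is a version with error terms of arguments which are
classical in characteristic $p$. It relies on the device of Bass and
Tate \cite{BT} of factoring polynomials of degree less than $p$. For
the lower bound on $\cd_p(K)$ we use Rost's norm varieties, which serve
a similar purpose in \cite{ILM}, together with the standard coarsening
of the valuation on an ultrapower.

Some questions are left open. We do not answer Serre's question for
arbitrary fields. What we obtain for them is the expected bound for the
decomposition groups of all valuations of residue characteristic $p$
(Corollary \ref{local}). We do not consider the opposite implication of
the Kato--Kuzumaki conjecture. We also give no criterion which decides
between the two values of $\cd_p(K)$ allowed by Theorem \ref{rank}.

\subsection{The unit filtration}\label{sec2}
For a field $F$ and a prime $p$ we set $k_n(F)=K_n^M(F)/p$. The
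following is the norm residue theorem of Rost and Voevodsky \cite{V2},
\cite{Vl}.
\begin{theorem}\label{nr}
If the characteristic of $F$ is not $p$, the Galois symbol
$k_n(F)\to H^n(F,\mu_p^{\otimes n})$ is an isomorphism for all $n$.
\end{theorem}
A field of characteristic zero is called $p$-special if the degree of
each of its finite extensions is a power of $p$. Over such a field
every polynomial of degree less than $p$ is a product of linear
factors. In particular the field contains $\mu_p$. Algebraic extensions
of $p$-special fields are $p$-special. For $F$ of characteristic zero
we denote by $F_{(p)}$ the fixed field of a Sylow pro-$p$ subgroup of
the absolute Galois group. It is $p$-special, and it is a union of
finite extensions of $F$ of degree prime to $p$.
\begin{cor}\label{crit}
For $F$ of characteristic zero one has $\cd_p(F)\le n$ if and only if
$k_{n+1}(F_{(p)})=0$.
\end{cor}
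\begin{proof}
A profinite group and its Sylow pro-$p$ subgroup $P$ have the same
$p$-dimension, and $\cd_p(P)\le n$ if and only if $H^{n+1}(P,\zz/p)=0$
(\cite[I.3.3, I.4.1]{Serre}). It remains to apply Theorem \ref{nr}.
\end{proof}

Unless stated otherwise, $p$ is from now on an odd prime and $(K,v)$ is
a henselian valued field of characteristic zero whose residue field has
characteristic $p$. Since $-1$ is a $p$-th power, symbols in $k_*(K)$
are alternating. The valuation extends uniquely to an algebraic closure
$\bar K$, where its values form an ordered $\qq$-vector space. We
identify a rational number $t$ with the element $t\,v(p)$ of this
space. Thus $v(p)=1$. The letters $s,t,\delta,\delta'$, when they are
compared with values of $v$, denote rational numbers.

Let $L$ be an algebraic extension of $K$. For $t>0$ set
$$U^t(L)=\{u\in L^*:\ v(u-1)\ge t\}.$$
Let $U^tk_*(L)$ be the ideal of $k_*(L)$ generated by the classes of
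the elements of $U^t(L)$. We also set $U^0(L)=L^*$ and
$U^0k_*(L)=k_*(L)$. The next lemma is well known. We recall its proof
because the value group is arbitrary.
\begin{lemma}\label{filt}
Let $K$ be $p$-special and $s,t>0$. Then:
\begin{enumerate}
\item $U^sk_*(K)\cdot U^tk_*(K)\subset U^{s+t}k_*(K)$;
\item $U^tk_*(K)=0$ if $t>p/(p-1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x,y\in K^*$ with $v(x)\ge s$ and $v(y)\ge t$. We have
$1-x(1-y)=(1-x)w$, where $w=1+xy/(1-x)$ lies in $U^{s+t}(K)$. The
Steinberg relations for $x(1-y)$ and for $x$ give
$$\{1-x,1-y\}=-\{w,x(1-y)\}.$$
This proves the first statement.

Let $\zeta$ be a primitive $p$-th root of unity and $\pi=\zeta-1$, so
that $v(\pi)=1/(p-1)$. If $v(u-1)>p/(p-1)$, the polynomial
$\pi^{-p}((1+\pi T)^p-u)$ is monic with integral coefficients, and its
reduction is $T^p+cT$ with $c\ne0$. By Hensel's lemma it has a root in
$K$. Hence $u$ is a $p$-th power.
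\end{proof}
The mixed terms in the $p$-th power of a sum have coefficients
divisible by $p$. Therefore, for any finite family of elements
$z_j\in\bar K$,
\begin{equation}\label{frob}
v\Bigl(\bigl(\sum_j z_j\bigr)^p-\sum_j z_j^p\Bigr)\ge
1+\min_j v(z_j^p).
\end{equation}

\subsection{Approximately independent elements}\label{sec3}
Let $a=(a_1,\dots,a_m)$ be a tuple of elements of $K^*$, $m\ge0$. We
write $\{a\}$ for the symbol $\{a_1,\dots,a_m\}$. For
$J\in\{0,\dots,p-1\}^m$ set $a^J=\prod a_j^{J_j}$. For a vector
$x=(x_J)\in K^{p^m}$ set
$$f_a(x)=\sum_J a^Jx_J^p,\qquad \mu_a(x)=\min_J v(a^Jx_J^p).$$
\begin{definition}\label{indep}
Let $\delta\ge0$. The tuple $a$ is $\delta$-independent over $K$ if
$$v(f_a(x))\le\mu_a(x)+\delta$$
for every nonzero $x\in K^{p^m}$.
\end{definition}
The empty tuple is $0$-independent. A subtuple of a
$\delta$-independent tuple is $\delta$-independent. If $a$ is
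$\delta$-independent for some $\delta$, the form $f_a$ is anisotropic.

Choose $\theta_j\in\bar K$ with $\theta_j^p=a_j$, and set
$$K_a=K(\theta_1,\dots,\theta_m),\qquad
\lambda_a(x)=\sum_J\theta^Jx_J.$$
By (\ref{frob}) we always have
\begin{equation}\label{err}
v(\lambda_a(x)^p-f_a(x))\ge 1+\mu_a(x).
\end{equation}
If $a$ is $\delta$-independent with $\delta<1$, this gives
\begin{equation}\label{ratio}
\lambda_a(x)^p/f_a(x)\in U^{1-\delta}(K_a)\qquad\mbox{for all }x\ne0.
\end{equation}
In particular, in this case $\lambda_a:K^{p^m}\to K_a$ is bijective and
$[K_a:K]=p^m$.

\begin{lemma}\label{values}
Let $K$ be $p$-special and let $a$ be $\delta$-independent with
$\delta<1$. Then for every $x\ne0$ one has
$$\{a_1,\dots,a_m,f_a(x)\}\in U^{1-\delta}k_{m+1}(K).$$
\end{lemma}
\begin{proof}
Consider the map $K_a^*\to K^*/U^{1-\delta}(K)$ which takes
$\lambda_a(x)$ to $f_a(x)$. By (\ref{ratio}), its composition with the
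injection of $K^*/U^{1-\delta}(K)$ into $K_a^*/U^{1-\delta}(K_a)$ is
given by the $p$-th power. So it is a homomorphism, and the same is
true of the map
$$\psi:K_a^*\to k_{m+1}(K)/U^{1-\delta}k_{m+1}(K),\qquad
\psi(\lambda_a(x))=\{a_1,\dots,a_m,f_a(x)\}.$$
We prove that $\psi=0$ by induction on $m$. For $m=0$ we have
$f_a(x)=x^p$.

Let $m>0$ and $a'=(a_1,\dots,a_{m-1})$. An element of $K_a$ is a
polynomial in $\theta_m$ of degree less than $p$ over the $p$-special
field $K_{a'}$. Factoring it, we see that $K_a^*$ is generated by
$\theta_m$ and by the elements $\lambda_{a'}(y)$ and
$\theta_m+\lambda_{a'}(y)$ with $y\ne0$. We have
$\psi(\theta_m)=\{a'\}\{a_m,a_m\}=0$. Let $y\ne 0$ and $w=f_{a'}(y)$.
By induction $\{a'\}\{w\}$ lies in $U^{1-\delta}k_m(K)$. Hence
$$\psi(\lambda_{a'}(y))=\{a'\}\{a_m,w\}=0.$$
The value of $f_a$ which corresponds to $\theta_m+\lambda_{a'}(y)$ is
$u=a_m+w$, and it is nonzero. The Steinberg relation $\{a_m/u,w/u\}=0$
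gives $\{a_m,u\}=\{a_m/u,w\}$. Therefore
$$\psi(\theta_m+\lambda_{a'}(y))=\{a'\}\{a_m/u,w\}=0.$$
\end{proof}

\begin{lemma}\label{approx}
Let $K$ be $p$-special, $0\le\delta<\delta'\le1$ and $b\in K^*$. Assume
that $a$ is $\delta$-independent and that $(a_1,\dots,a_m,b)$ is not
$\delta'$-independent. Then there is $x\ne0$ such that
$$b/f_a(x)\in U^{(\delta'-\delta)/p}(K).$$
\end{lemma}
\begin{proof}
By assumption there are vectors $x_0,\dots,x_{p-1}\in K^{p^m}$, not all
zero, such that
$$v\Bigl(\sum_{i}b^if_a(x_i)\Bigr)>\mu+\delta',\qquad\mbox{where}\quad
\mu=\min_i\,(\mu_a(x_i)+i\,v(b)).$$
Choose $\eta\in\bar K$ with $\eta^p=b$ and consider the polynomial
$$g(T)=\sum_{i=0}^{p-1}\lambda_a(x_i)T^i\in K_a[T].$$
Inequality (\ref{err}) for the tuple $(a_1,\dots,a_m,b)$, together with
$\delta'\le 1$, shows that
$$p\,v(g(\eta))\ge\mu+\delta'.$$
Let $w$ be the Gauss valuation on $\bar K[T]$ given by
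$w(\sum h_iT^i)=\min v(h_i\eta^i)$. Take an index $i$ at which the
minimum defining $\mu$ is attained. By (\ref{ratio}) and the
independence of $a$,
$$p\,w(g)\le v(f_a(x_i))+i\,v(b)\le\mu+\delta.$$
Thus $g\ne0$ and $v(g(\eta))-w(g)\ge(\delta'-\delta)/p$.

Since $K_a$ is $p$-special, $g$ is a constant multiple of a product of
fewer than $p$ factors $T-\tau_j$ with $\tau_j\in K_a$. As $w$ is
additive on products, we get
$$\sum_j\bigl(v(\eta-\tau_j)-\min(v(\eta),v(\tau_j))\bigr)\ge
(\delta'-\delta)/p.$$
One of the terms, say the one for the root $\tau$, is at least
$s=(\delta'-\delta)/p^2$. Since $s>0$, this forces $v(\tau)=v(\eta)$
and $\tau/\eta=1+z$ with $v(z)\ge s$. Then
$$v(\tau^p/b-1)=v((1+z)^p-1)\ge\min(ps,1+s)=ps.$$
Write $\tau=\lambda_a(x)$. Since $ps=(\delta'-\delta)/p\le1-\delta$,
the lemma follows from (\ref{ratio}).
\end{proof}

\begin{proposition}\label{dep}
Let $K$ be $p$-special, $n\ge1$ and $0<\delta\le1/2$. If
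$(a_1,\dots,a_n)$ is not $\delta$-independent, then
$$\{a_1,\dots,a_n\}\in U^{\delta/(np)}k_n(K).$$
\end{proposition}
\begin{proof}
Let $m$ be the largest integer between $0$ and $n$ such that
$a=(a_1,\dots,a_m)$ is $(m\delta/n)$-independent. Then $m<n$, and
$(a_1,\dots,a_{m+1})$ is not $((m+1)\delta/n)$-independent. By Lemma
\ref{approx} we have $a_{m+1}=u f_a(x)$ with
$u\in U^{\delta/(np)}(K)$. By Lemma \ref{values} the symbol
$\{a\}\{f_a(x)\}$ lies in $U^{1/2}k_{m+1}(K)$. Hence
$\{a_1,\dots,a_{m+1}\}$ lies in the ideal $U^{\delta/(np)}k_*(K)$, and
so does its multiple $\{a_1,\dots,a_n\}$.
\end{proof}

\subsection{Symbols and Fermat hypersurfaces}
In this section we prove Theorem \ref{main}. For $u\in K^*$ and
$b=(b_1,\dots,b_r)\in (K^*)^r$ denote by $X(u,b)$ the hypersurface of
degree $p$ in $\pp^{p^r}$ with equation
$$uy^p=f_b(x).$$
Proposition \ref{dep} will be used when $b$ is far from independent.
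The next lemma covers the other case.
\begin{lemma}\label{double}
Let $0\le\delta<1$ and $t>\delta$. Assume that $u\in U^t(K)$, that $b$
is $\delta$-independent, and that $X(u,b)$ has a $K$-point. Then
$\{u,b_1,\dots,b_r\}$ lies in $U^{2s}k_{r+1}(K)$, where
$$s=\min\Bigl(t-\delta,\ (1-\delta)\frac{p}{p-1}\Bigr).$$
\end{lemma}
\begin{proof}
Since $f_b$ is anisotropic, the given point has $y\ne0$. So $u=f_b(x)$
for some vector $x$. Let $x_0$ be the coordinate of $x$ with index
$J=0$, let $z=x_0-1$, and let $x'$ be the vector obtained from $x$ by
replacing $x_0$ with $z$. If $x'=0$ then $u=1$ and there is nothing to
prove. Otherwise set $\mu=\mu_b(x')$. We have $v(z)\ge\mu/p$ and
$$f_b(x')=(u-1)-\sum_{i=1}^{p-1}\binom{p}{i}z^i.$$
The independence of $b$ gives
$$\mu+\delta\ge v(f_b(x'))\ge
\min\Bigl(t,\ 1+\frac{\mu}{p},\ 1+\frac{(p-1)\mu}{p}\Bigr).$$
Hence $\mu$ is at least one of the numbers $t-\delta$,
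$(1-\delta)p/(p-1)$, $(1-\delta)p$. In all cases $\mu\ge s>0$.

It follows that $x_0=1+z$ is a unit and that the elements
$y_J=b^J(x_J/x_0)^p$, $J\ne0$, have valuation at least $s$. Therefore
$$u/x_0^p=1+\sum_{J\ne0}y_J=w\prod_{J\ne0}(1+y_J)\qquad
\mbox{with } w\in U^{2s}(K).$$
It remains to check that $\{1+y_J\}\{b\}=0$. We may assume that
$y_J\ne0$. The Steinberg relation for $-y_J$ gives
$\{1+y_J,b^J\}=0$. Choose $j$ with $J_j\ne0$. Since symbols are
alternating,
$$J_j\{b\}=\{b_1,\dots,b_{j-1},b^J,b_{j+1},\dots,b_r\},$$
and this class is killed by $\{1+y_J\}$. As $J_j$ is prime to $p$, we
are done.
\end{proof}

\begin{proposition}\label{step}
Let $K$ be $p$-special, $r\ge0$ and $c=1/(8p^2(r+1)^2)$. Let $j\ge0$ be
an integer, $u\in U^{jc}(K)$ and $b\in(K^*)^r$. If $X(u,b)$ has a
$K$-point, then
$$\{u,b_1,\dots,b_r\}\in U^{(j+1)c}k_{r+1}(K).$$
\end{proposition}
\begin{proof}
Denote the symbol by $\sigma$. Set $t=jc$ and $t_0=1/(2p(r+1))$. Note
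that $t_0=4p(r+1)c$ is an integer multiple of $c$.

A point of $X(u,b)$ gives a nontrivial zero of the form attached to the
tuple $(b_1,\dots,b_r,u)$. This tuple is therefore not
$(1/2)$-independent, and $\sigma\in U^{t_0}k_{r+1}(K)$ by Proposition
\ref{dep}. If $t<t_0$ then $t+c\le t_0$, and the proof is complete.

Assume that $t\ge t_0$ and set $\delta=t_0/4$. If $b$ is not
$\delta$-independent, then $r\ge1$ and Proposition \ref{dep} shows that
$\{b\}\in U^{\delta/(rp)}k_r(K)$. Since $\delta/(rp)\ge c$, the claim
follows from Lemma \ref{filt}(1).

If $b$ is $\delta$-independent, Lemma \ref{double} shows that
$\sigma\in U^{2s}k_{r+1}(K)$, where either
$$2s=2t-t_0/2\ge t+c\qquad\mbox{or}\qquad
2s=2(1-\delta)\frac{p}{p-1}>\frac{p}{p-1}.$$
In the first case we are done. In the second case $\sigma=0$ by Lemma
\ref{filt}(2).
\end{proof}

Following \cite{KK}, a field $F$ is called $C_i^q$ if it has the
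following property. For every finite extension $L$ of $F$ and every
hypersurface $X$ of degree $d$ in $\pp^N_L$ with $d^i\le N$, the group
$K^M_q(L)$ is generated by the norms from the finite extensions $L'$ of
$L$ such that $X(L')\ne\emptyset$. Algebraic extensions of $C_r$ fields
are $C_r$ (\cite[II.4.5]{Serre}), so a $C_r$ field is $C_r^0$.
\begin{theorem}\label{main}
Let $p$ be any prime and let $K$ be any henselian valued field whose
residue field has characteristic $p$. If $K$ is $C_i^q$, then
$\cd_p(K)\le i+q$. In particular, if $K$ is $C_r$, then
$\cd_p(K)\le r$.
\end{theorem}
\begin{proof}
A field of characteristic $p$ has $\cd_p\le1$
(\cite[II.2.2]{Serre}), and a $C_0^0$ field is algebraically closed. We
may therefore assume that $K$ has characteristic zero.

The property $C_i^q$ passes to any algebraic extension $E$ of $K$.
Indeed, a hypersurface over $E$ and an element of $K^M_q(E)$ are
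defined over a finite subextension $L$, and the restriction to $E$ of a
norm from $L'$ is a sum of norms from the factors of $L'\otimes_LE$. So
we may assume that $K$ is $p$-special. By Corollary \ref{crit} we have
to show that $k_{i+q+1}(K)=0$.

Let $p$ be odd and let $c$ be the constant of Proposition \ref{step}
for $r=i$. We prove by descending induction on $j\ge0$ that
\begin{equation}\label{claim}
U^{jc}k_{i+1}(L)\cdot k_q(L)=0\quad
\mbox{for all finite extensions $L$ of $K$.}
\end{equation}
For large $j$ this holds by Lemma \ref{filt}(2). Assume that it holds
for $j+1$. The group $U^{jc}k_{i+1}(L)$ is generated by the symbols
$\sigma=\{u,b_1,\dots,b_i\}$ with $u\in U^{jc}(L)$. Let
$\beta\in k_q(L)$. The hypersurface $X(u,b)$ has degree $p$ in
$\pp^{p^i}_L$. Hence $\beta=\sum_h N_{L_h/L}(\beta_h)$, where each
$L_h$ is a finite extension over which $X(u,b)$ has a point.
Proposition \ref{step}, applied to the field $L_h$, shows that
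$\sigma_{L_h}\in U^{(j+1)c}k_{i+1}(L_h)$. By the projection formula and
the inductive assumption,
$$\sigma\beta=\sum_hN_{L_h/L}(\sigma_{L_h}\beta_h)=0.$$
This proves (\ref{claim}). For $j=0$ it says that $k_{i+q+1}(L)=0$.

For $p=2$ the argument is classical and does not need the valuation.
One replaces $X(u,b)$ by the quadric $uy^2=\varphi(x)$, where
$\varphi=\bigotimes_j\langle1,-b_j\rangle$. Over a field where this
quadric has a point, the Pfister form
$\varphi\otimes\langle1,-u\rangle$ is hyperbolic, and $\sigma$ vanishes
by \cite{EL}. The projection formula then gives $\sigma\beta=0$
directly.
\end{proof}
\begin{remark}\rm
In characteristic zero the proof uses the hypothesis only for diagonal
forms of degree $p$ in $p^i+1$ variables.
\end{remark}
\begin{cor}\label{local}
Let $F$ be any $C_r$ field and $v$ a valuation of $F$ with residue
characteristic $p>0$. Then the decomposition groups of $v$ in the
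absolute Galois group of $F$ have cohomological $p$-dimension at most
$r$.
\end{cor}
\begin{proof}
The henselization of $F$ is algebraic over $F$, so it is $C_r$.
\end{proof}
\begin{cor}\label{all}
Let $K$ be a henselian $C_r$ field, of any characteristic, whose
residue field $\kappa$ satisfies $\cd(\kappa)\le3$. Then
$\cd(K)\le r$.
\end{cor}
\begin{proof}
By Theorem \ref{main} it is enough to bound $\cd_l(K)$ for a prime $l$
invertible in $\kappa$. This is the standard tame case. Passing to an
algebraic extension, we may assume that the absolute Galois group of
$K$ is a pro-$l$ group. Let $\Gamma$ be the value group, and set
$n=\cd_l(\kappa)\le3$ and $g=\dim_{\ff_l}\Gamma/l\Gamma$.

There is an anisotropic form of degree $l$ over $\kappa$ in
$N>l^{n-1}$ variables. For $n=0$ take $x^l$. For $n=1,2,3$, Theorem
\ref{nr} provides a nonzero symbol of length $n$ modulo $l$. One takes,
respectively, the norm form of the Kummer extension, the reduced norm
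$\mathrm{Nrd}$ of the symbol algebra, and the form
$\mathrm{Nrd}(x)-e\,\mathrm{Nrd}(y)$, where $e$ is the third entry of
the symbol (\cite[\S1]{KM}).

Let $f$ be a lift of this form to the valuation ring. Its values at
nonzero vectors are nonzero and have valuation in $l\Gamma$. Let
$t_1,\dots,t_h\in K^*$ have linearly independent valuations in
$\Gamma/l\Gamma$. Then the form $\sum_I t^If(x_I)$, where
$I\in\{0,\dots,l-1\}^h$, is anisotropic in $Nl^h$ variables. Hence
$n+h\le r$. So $g$ is finite and $n+g\le r$. The inertia group is
isomorphic to $\zz_l^g$, and therefore $\cd_l(K)\le n+g\le r$.
\end{proof}

\subsection{The approximate $p$-rank}
We return to the conventions of Section \ref{sec2}.
\begin{definition}
The approximate $p$-rank $\rho(K)$ is the supremum of the integers
$m\ge 0$ such that for every $\delta>0$ there is a $\delta$-independent
tuple of length $m$ over $K_{(p)}$.
\end{definition}
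Any two choices of $K_{(p)}$ are conjugate, so they are isomorphic as
valued fields and give the same number.
\begin{theorem}\label{rank}
One has $\rho(K)\le\cd_p(K)\le\rho(K)+1$.
\end{theorem}
We need two lemmas for the lower bound. In the first of them we use
Definition \ref{indep} with $\delta=0$, where it makes sense for any
valued field.
\begin{lemma}\label{nonzero}
Let $(E,w)$ be a valued field whose residue field $\kappa$ has
characteristic $p$, and let $a=(a_1,\dots,a_m)$ be $0$-independent over
$E$. Then $\{a\}\ne0$ in $k_m(E)$.
\end{lemma}
\begin{proof}
Let $O$ be the valuation ring and $G$ the value group. The sequence of
$\ff_p$-vector spaces
$$0\to O^*/O^{*p}\to E^*/E^{*p}\to G/pG\to0$$
is exact. Choose a retraction of $E^*/E^{*p}$ onto $O^*/O^{*p}$, and
let $\epsilon:E^*\to\kappa^*/\kappa^{*p}$ be its composition with the
reduction map. Define a homomorphism
$$D:E^*\to V=(G\otimes\kappa)\oplus\Omega^1_\kappa,\qquad
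D(x)=(w(x)\otimes1,\ \dlog\epsilon(x)).$$
It vanishes on $-1$ and on the units with residue $1$.

Let $x\ne0,1$. If $w(x)>0$ or $w(1-x)>0$, one of $D(x)$, $D(1-x)$ is
zero. If $w(x)<0$, they are equal. In the remaining case $x$ and $1-x$
are units, and both vectors are multiples of $d\bar x$. So $D$ extends
to a ring homomorphism from $k_*(E)$ to the exterior algebra of $V$
over $\kappa$. It is enough to show that $D(a_1),\dots,D(a_m)$ are
linearly independent over $\kappa$.

Since $f_a$ is anisotropic, the $a_j$ span a subspace of dimension $m$
in $E^*/E^{*p}$. Choose a basis $c_1,\dots,c_m$ of this subspace such
that $w(c_1),\dots,w(c_n)$ are linearly independent in $G/pG$ and
$c_{n+1},\dots,c_m$ are units. Up to $p$-th powers, the monomials $c^J$
are a permutation of the monomials $a^J$. Hence $c$ is
$0$-independent. It follows that the residues of $c_{n+1},\dots,c_m$
are $p$-independent in $\kappa$, so that their logarithmic
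differentials are linearly independent. Therefore the vectors $D(c_j)$
are linearly independent. They span the same subspace of $V$ as the
vectors $D(a_j)$.
\end{proof}
The second lemma is a routine consequence of the following theorem of
Rost, see \cite[Theorem 1.21]{SJ}.
\begin{theorem}\label{rost}
Let $F$ be a field of characteristic zero containing $\mu_p$, and let
$\sigma\in k_m(F)$, $m\ge2$, be a nonzero symbol. There is a smooth
projective irreducible variety $Z$ over $F$ such that $\sigma$ vanishes
over $F(Z)$, and such that $Z$ has a closed point of degree prime to
$p$ over every extension of $F$ over which $\sigma$ vanishes.
\end{theorem}
For $m=1$ the spectrum of the Kummer extension has the same properties.
\begin{lemma}\label{family}
Let $m\ge1$, $F_0=\qq(\mu_p)$ and $T=(\mathbf{G}_m)^m$. There is a
projective morphism $Y\to T$ over $F_0$ such that for every extension
$F$ of $F_0$ and every $a\in T(F)$ the fiber $Y_a$ has the following
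properties:
\begin{enumerate}
\item if $Y_a(F)\ne\emptyset$, then $\{a\}=0$ in $k_m(F)$;
\item if $\{a\}=0$ and $F$ is $p$-special, then $Y_a(F)\ne\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t_1,\dots,t_m$ be the coordinates on $T$. Let $Z$ be the variety
of Theorem \ref{rost} for the symbol $\{t_1,\dots,t_m\}$ over $F_0(T)$.
By Hironaka's theorem, $Z$ is the generic fiber of a projective
morphism $Y\to T$ with $Y$ smooth over $F_0$ and irreducible.

A regular system of parameters at a point $y$ of $Y$ defines a
specialization homomorphism $k_m(F_0(Y))\to k_m(F_0(y))$. It takes a
symbol whose entries are units at $y$ to the symbol of their values.
Since $\{t_1,\dots,t_m\}$ vanishes over $F_0(Y)$, we get the first
property.

Assume that $\{a\}=0$. Embed $F_0(T)$ in the rational function field
$F'=F(z_1,\dots,z_m)$ by $t_j\mapsto a_jz_j^p$. The symbol
$\{t_1,\dots,t_m\}$ vanishes over $F'$, so $Z_{F'}$ has a zero-cycle of
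degree prime to $p$. Specializing the variables $z_j$ to $1$, one at a
time, we obtain a zero-cycle of the same degree on $Y_a$. If $F$ is
$p$-special, one of the points of this cycle is rational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
We may assume that $K$ is $p$-special.

Suppose that $m=\rho(K)$ is finite. There is $\delta$ with
$0<\delta\le1/2$ such that no tuple of length $m+1$ is
$\delta$-independent. By Proposition \ref{dep} we have
$k_{m+1}(K)=U^sk_{m+1}(K)$ with $s=\delta/((m+1)p)$. For $t\ge0$ the
group $U^tk_{m+2}(K)$ is generated by the products $\{u\}\beta$ with
$u\in U^t(K)$ and $\beta\in k_{m+1}(K)$. By Lemma \ref{filt}(1) it is
contained in $U^{t+s}k_{m+2}(K)$. Iterating and using Lemma
\ref{filt}(2), we get $k_{m+2}(K)=0$. This proves the upper bound.

For the lower bound, let $m\ge1$ be an integer with $m\le\rho(K)$, and
assume that $k_m(K)=0$. For each $N\ge1$ choose a $(1/N)$-independent
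tuple $a^{(N)}$ of length $m$. By Lemma \ref{family}(2), the fiber of
$Y$ over $a^{(N)}$ has a $K$-point. Let $E$ be the ultrapower of $K$
with respect to a nonprincipal ultrafilter on the positive integers,
and let $a\in(E^*)^m$ be the class of the sequence $a^{(N)}$. The
points just found define an $E$-point of $Y_a$. By Lemma
\ref{family}(1), $\{a\}=0$ in $k_m(E)$.

The valuation $v$ induces a valuation $v_E$ on $E$. Let $\Delta$ be the
convex subgroup of its value group which consists of the elements
$\gamma$ such that $N|\gamma|\le v_E(p)$ for all integers $N\ge1$. Let
$w$ be the valuation $v_E$ modulo $\Delta$. Since
$v_E(p)\notin\Delta$, the residue field of $w$ has characteristic $p$.
For a nonzero vector $x\in E^{p^m}$ and any $N\ge1$, the choice of the
tuples gives
$$0\le N\bigl(v_E(f_a(x))-\min_Jv_E(a^Jx_J^p)\bigr)\le v_E(p).$$
Hence $a$ is $0$-independent with respect to $w$. By Lemma
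\ref{nonzero} we have $\{a\}\ne0$, which is a contradiction. So
$k_m(K)\ne0$ and $\cd_p(K)\ge m$.
\end{proof}

\subsection{Splitting fields}
We keep the conventions of Section \ref{sec2}. Over a complete
discretely valued field, Srimathy splits all classes of degree at least
$2$ by adjoining $p$-th roots of a uniformizer and of lifts of a
$p$-basis of the residue field (see \cite[\S1]{Dutta}). In general, a
sufficiently independent tuple of length $\rho(K)$ can be used in the
same way.
\begin{theorem}\label{split}
Let $K$ be $p$-special and assume that $m=\rho(K)$ is finite. There is
a Kummer extension $L$ of $K$ of degree $p^m$ such that the map
$k_n(K)\to k_n(L)$ is zero for all $n\ge2$.
\end{theorem}
\begin{proof}
Choose $\delta'$ with $0<\delta'\le1$ such that no tuple of length
$m+1$ is $\delta'$-independent. Choose $\delta$ with
$0<\delta<\min(\delta',1/4)$ and a $\delta$-independent tuple $a$ of
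length $m$. Set $L=K_a$ and $t=(\delta'-\delta)/p$.

Let $b\in K^*$. By Lemma \ref{approx} there is a vector $x$ with
$v(b-f_a(x))\ge v(b)+t$. Then $v(f_a(x))=v(b)$, and so
$\mu_a(x)\ge v(b)-\delta$. Apply the same argument to the remainder
$b-f_a(x)$, if it is nonzero, and continue. Since $t$ is a positive
rational number, after finitely many steps we obtain
$$b=f_a(x_1)+\dots+f_a(x_N)+b',\qquad v(b')\ge v(b)+1,\quad
\mu_a(x_j)\ge v(b)-\delta.$$
Let $\lambda=\sum_j\lambda_a(x_j)\in L$. It is a sum of elements whose
$p$-th powers have valuation at least $v(b)-\delta$ and add up to
$b-b'$. By (\ref{frob}),
$$v(\lambda^p-b)\ge v(b)+1-\delta.$$
Thus the image of $k_1(K)$ in $k_1(L)$ lies in $U^{1-\delta}k_1(L)$. By
Lemma \ref{filt}(1), for $n\ge2$ the image of $k_n(K)$ lies in
$U^{2-2\delta}k_n(L)$. This group is zero by Lemma \ref{filt}(2),
because $2-2\delta>3/2\ge p/(p-1)$.
\end{proof}
\begin{cor}\label{index}
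Let $K$ be a henselian valued field of characteristic zero and odd
residue characteristic $p$, and assume that $d=\cd_p(K)$ is finite.
Then:
\begin{enumerate}
\item for $n\ge2$ and any $j$, every finite set of classes in
$H^n(K,\mu_p^{\otimes j})$ is split by a finite extension whose degree
is not divisible by $p^{d+1}$;
\item a central simple algebra over $K$ of period $p^s$ has index
dividing $p^{sd}$.
\end{enumerate}
If $K$ is $C_r$, both statements hold with $r$ in place of $d$.
\end{cor}
\begin{proof}
By Theorem \ref{rank}, $m=\rho(K)\le d$. By Theorems \ref{nr} and
\ref{split}, the classes vanish over an extension
$K_{(p)}(\theta_1,\dots,\theta_m)$ of $K_{(p)}$ of degree $p^m$, where
$\theta_h^p\in K_{(p)}$. They vanish already over
$K'(\theta_1,\dots,\theta_m)$ for some finite subextension $K'$ of
$K_{(p)}$ containing all $\theta_h^p$. The degree of this field over
$K$ is $p^m[K':K]$, and $[K':K]$ is prime to $p$. This proves the first
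statement.

Let $A$ have period $p^s$ with $s\ge1$. Apply the first statement to
the class $p^{s-1}[A]\in H^2(K,\mu_p)$. We get a finite extension $L$
over which the period of $A$ divides $p^{s-1}$. The field $L$ is
henselian and $\cd_p(L)\le d$. The index of $A$ is a power of $p$ which
divides the product of $[L:K]$ and the index of $A_L$. The second
statement follows by induction on $s$. The last assertion follows from
Theorem \ref{main}.
\end{proof}

\end{document}
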